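\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\mg}{\mathfrak m}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Xc}{\mathcal X}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\partial}
\DeclareMathOperator{\Wr}{Wr}
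\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Elliptic Bethe subalgebras and the Inozemtsev chain]
{Elliptic Bethe subalgebras of the group algebra of the symmetric group
and the spectrum of the Inozemtsev chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct commutative subalgebras of $\C[\Sg_n]$ parametrized by the phase
space of the elliptic Calogero--Moser system. Their spectra are the fibers of
an elliptic Wronski map. One of them contains the Hamiltonian of the Inozemtsev
spin chain. We prove that this subalgebra is maximal commutative and has simple
spectrum, and we compute the energies. This gives a complete solution of the
$GL_N$ Inozemtsev chain for every $N$, every length and every interaction range.
\end{abstract}

\maketitle

\section{Introduction}

Mukhin, Tarasov and Varchenko \cite{MTV1} found two families of maximal
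commutative subalgebras of the group algebra $\C[\Sg_n]$, the Bethe subalgebras
of Gaudin type and of {\sl XXX\/} type. Their spectra are fibers of the Wronski
map and of the discrete Wronski map. The homogeneous member of the second family
contains the Hamiltonian of the Heisenberg chain and has simple spectrum. This
is the precise form of the completeness of the Bethe ansatz for that chain, see
also \cite{MTV2}.

Here we construct an elliptic family $\Bc_n(z,p)$ and use it to solve the
Inozemtsev chain \cite{I1}. For $n\ge2$ and $\kappa>0$, the Hamiltonian of this
chain is
\begin{equation}\label{H}
H=\sum_{1\le a<b\le n}J(a-b)\,\si_{ab}\in\C[\Sg_n],\qquad
J(d)=\sum_{m\in\Z}\frac1{\sinh^2\kappa(d+mn)},
\end{equation}
where $\si_{ab}$ is a transposition. It acts on $(\C^N)^{\otimes n}$ for every
$N$. After rescaling, $H$ tends to the Heisenberg Hamiltonian as
$\kappa\to\infty$, and, up to an additive constant, to the Haldane--Shastry
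Hamiltonian as $\kappa\to0$.

For $\operatorname{Re}T>0$ consider the odd theta function
\begin{equation}\label{theta}
\theta(x)=\mathrm{const}\cdot\sum_{m\ge0}(-1)^me^{-m(m+1)T}\sin(2m+1)x,
\qquad\theta'(0)=1 .
\end{equation}
Define the \emph{elliptic Wronskian} of polynomials $f_1,\dots,f_N$ by
\begin{equation}\label{Wr}
\Wr_\theta[f_1,\dots,f_N](u)=\prod_{j<k}\theta(\der_{u_j}-\der_{u_k})\,
f_1(u_1)\cdots f_N(u_N)\Big|_{u_1=\dots=u_N=u}.
\end{equation}
It is multilinear and skew-symmetric. If $f_1,\dots,f_N$ is a basis of
$U\subset\C[u]$, let $\Wr_\theta(U)$ be the monic multiple of \eqref{Wr}. Set
\[
W_{n,\kappa}(u)=\sum_{\pi}(-1)^{|\pi|}\,u^{n-2|\pi|}\prod_{\{a,b\}\in\pi}J(a-b),
\]
where $\pi$ runs over the \emph{matchings} of $\{1,\dots,n\}$, that is, sets of
disjoint pairs. Let $M_\la$ be the irreducible $\Sg_n$-module of a partition
$\la\vdash n$.

\begin{thm}\label{main}
Let $n\ge2$, $\kappa>0$ and $T=n\kappa$. The subalgebra
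$\Ac_{n,\kappa}\subset\C[\Sg_n]$ defined in Section~\ref{homo} has the following
properties.
\begin{enumerate}
\item[i)] It is a maximal commutative subalgebra and contains $H$.
\item[ii)] Its action on $\bigoplus_{\la\vdash n}M_\la$ is diagonalizable with
simple spectrum.
\item[iii)] For every $N$, its joint eigenspaces in $(\C^N)^{\otimes n}$ are
irreducible $GL_N$-modules. They are in bijection with the $N$-dimensional
subspaces $U\subset\C[u]$ such that
\begin{equation}\label{BAE}
\Wr_\theta(U)=W_{n,\kappa}.
\end{equation}
The eigenspace has highest weight $\la$ if and only if $U$ has a basis of
degrees $\la_j+N-j$, $j=1,\dots,N$.
\item[iv)] Every solution of \eqref{BAE} has multiplicity one and has a basis
of real polynomials.
\end{enumerate}
\end{thm}

The generators of $\Ac_{n,\kappa}$ are explicit, and their eigenvalues are
linear functions of the Pl\"ucker coordinates of $U$. The eigenvalues of $H$ are
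computed in Theorem~\ref{energy} from a second, multilinear, system of
equations. For $N=2$, equation \eqref{BAE} says that $U$ has a basis with
\[
\sum_{m\in\Z}(-1)^me^{-m(m+1)n\kappa}\,
f_1\bigl(u+(2m+1)i\bigr)\,f_2\bigl(u-(2m+1)i\bigr)=W_{n,\kappa}(u).
\]
As $\kappa\to\infty$, equation \eqref{BAE} turns into the discrete Wronskian
equation of \cite[Theorem~8.1]{MTV1}, up to an affine change of $u$.

Inozemtsev \cite{I2} expressed eigenvectors of $H$ for $N=2$ through
eigenfunctions of the quantum elliptic Calogero--Sutherland operator, subject to
transcendental Bethe equations. A detailed account is given by Klabbers and
Lamers \cite{KL}. As far as we know, completeness of that ansatz has been proved
only for at most two overturned spins, and the spectrum of the finite chain has
not been described for $N>2$. Integrability of the chain was proved by Chalykh
\cite{C2}, who obtained commuting higher Hamiltonians from the elliptic Dunkl
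operators of \cite{BFV}.

The general subalgebra $\Bc_n(z,p)$ depends on positions $z_1,\dots,z_n$ on an
elliptic curve and on momenta $p_1,\dots,p_n$. Its spectrum is the fiber of
$\Wr_\theta$ over the generating polynomial of the Calogero--Moser integrals at
$(z,p)$. It is maximal commutative whenever the differentials of these integrals
are independent at $(z,p)$, see Theorem~\ref{spec}. We also obtain a reality
theorem of Shapiro type for the elliptic Wronskian, see Corollary~\ref{real}.

\begin{example}
Let $n=3$ and $\eta=\theta'/\theta$. Formula \eqref{bmu} with $\mu=(2)$ shows
that $\Bc_3(z,p)$ contains
\[
p_1\si_{23}+p_2\si_{13}+p_3\si_{12}+
\bigl(\eta(z_1-z_2)+\eta(z_2-z_3)+\eta(z_3-z_1)\bigr)
(\si_{12}\si_{23}-\si_{23}\si_{12}).
\]
Unless this element is central, it spans $\Bc_3(z,p)$ together with the center.
\end{example}

We use several known ideas. Substituting elliptic Dunkl operators into
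Calogero--Moser Hamiltonians written in the dynamical variables is due to
Etingof, Felder, Ma and Veselov \cite{EFMV}, see also \cite{C1}, \cite{C2}. The
relation of Bethe algebras to the center of the rational Cherednik algebra comes
from \cite{MTV3}, and the relation of colliding particles to Schubert cells from
Wilson \cite{W}. We rely on the universal Pl\"ucker coordinates of Karp and
Purbhoo \cite{KP} and on Krichever's pole dynamics \cite{Kr}.

The new step is to let the whole center of the \emph{rational} Cherednik algebra
act through the \emph{elliptic} Dunkl operators. The Inozemtsev chain corresponds
to an equilibrium of the Calogero--Moser system, where the integrals are not
independent. To get simplicity of the spectrum there, we find another real point
of the same level set at which they are independent.

Section~\ref{wronski} concerns the elliptic Wronski map. The subalgebras
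$\Bc_n(z,p)$ are defined in Section~\ref{def} and their spectra are found in
Section~\ref{more}. Section~\ref{sol} describes the level set of the
equilibrium. In Section~\ref{homo} we prove Theorem~\ref{main} and compute the
energies. Three determinant identities are collected in the Appendix. The letter
$i$ always means $\sqrt{-1}$.

\section{Elliptic Wronski map}\label{wronski}

The function \eqref{theta} has simple zeros at the points of
$\Gamma=\pi\Z+iT\Z$, and
\[
\theta(x+\pi)=-\theta(x),\qquad\theta(x+iT)=-e^{T-2ix}\theta(x).
\]
Set
\[
\eta=\frac{\theta'}\theta,\qquad
\wp(x)=-\eta'(x)=\sum_{m\in\Z}\frac1{\sin^2(x+imT)},\qquad
\Phi(z,x)=\frac{\theta(z+x)}{\theta(z)\,\theta(x)}.
\]
Thus $\wp$ differs from the Weierstrass function by a constant. We have
\begin{equation}\label{Phi}
\Phi(z,x+\pi)=\Phi(z,x),\quad\Phi(z,x+iT)=e^{-2iz}\Phi(z,x),\quad
\Phi(z,x)=x^{-1}+\eta(z)+O(x).
\end{equation}

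Let $\la\vdash n$ have at most $N$ parts, and let $d_\la=\dim M_\la$. The
Schubert cell $\Omega_\la\cong\C^n$ consists of the spaces $V\subset\C[u]$ with
a basis $f_1,\dots,f_N$ of degrees $\la_j+N-j$. Scale the basis so that
$\Wr(V)=\det\bigl(f_k^{(N-j)}(u)\bigr)$ is monic. For a partition $\mu$ set
\[
\Delta_\mu(V)=\det\bigl(f_k^{(\mu_j+N-j)}(0)\bigr)_{j,k=1}^N,
\]
and set $\Delta_\mu=0$ if $\mu$ has more than $N$ parts. These Pl\"ucker
coordinates vanish unless $\mu\subset\la$. They generate the polynomial algebra
$\C[\Omega_\la]$, which is graded by $\deg\Delta_\mu=n-|\mu|$. Let $\Pc_n$ be
the space of monic polynomials of degree $n$. The map $\Wr:\Omega_\la\to\Pc_n$
is finite of degree $d_\la$.

For $B\subset\{1,\dots,n\}$ let $\Sg_B$ be the group of permutations of $B$. Let
$\chi^\mu$ be the character of $M_\mu$. For $y\in\C^n$ set
\[
\beta_\mu(y)=\sum_{|B|=|\mu|}\ \sum_{\si\in\Sg_B}\chi^\mu(\si)\,\si
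\prod_{b\notin B}y_b\in\C[\Sg_n].
\]

\begin{thm}[{\cite[Theorem 1.3]{KP}}]\label{KP}
The elements $\beta_\mu(y)$ commute and generate the Bethe subalgebra of Gaudin
type. Their joint eigenvalues on $M_\la$ are the collections
$(\Delta_\mu(V))_\mu$, where $V\in\Omega_\la$ and $\Wr(V)=\prod_a(u+y_a)$. The
dimension of a generalized eigenspace equals the multiplicity of $V$ in the
fiber.
\end{thm}

In particular, for generic $y$ there are $d_\la$ distinct joint eigenvalues.

We regard the Schur functions $s_\mu$ as polynomials in the power sums
$\xi_1,\xi_2,\dots$. Define numbers $r_{kl}$ and polynomials $c_\mu(u)$ by
\begin{gather}
\wp(x-x')-\frac1{(x-x')^2}=\sum_{k,l\ge1}r_{kl}\,x^{k-1}x'^{\,l-1},\notag\\
c_\mu(u)=\exp\Bigl(u\der_{\xi_1}+\frac12\sum_{k,l}r_{kl}\,
\der_{\xi_k}\der_{\xi_l}\Bigr)s_\mu\,\Big|_{\xi=0}.\label{cmu}
\end{gather}
For $U\in\Omega_\la$ set $\widehat U=(\theta(\der_u)/\der_u)^N\,U$. The map
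$U\mapsto\widehat U$ is an automorphism of $\Omega_\la$.

\begin{lem}\label{WrPl}
We have $\Wr_\theta(U)=\sum_\mu c_\mu(u)\,\Delta_\mu(\widehat U)$. The map
$\Wr_\theta:\Omega_\la\to\Pc_n$ makes $\C[\Omega_\la]$ a free $\C[\Pc_n]$-module
of rank $d_\la$.
\end{lem}

\begin{proof}
Multiplication by $\xi_k/k$ is adjoint to $\der_{\xi_k}$ for the scalar product
in which the $s_\mu$ are orthonormal. Hence
$F=\sum_\mu c_\mu s_\mu=\exp\bigl(u\xi_1+\frac12\sum r_{kl}\xi_k\xi_l/kl\bigr)$.
The function $\ell(x)=\log(\theta(x)/x)$ satisfies
$\ell(x-x')=\ell(x)+\ell(x')+\sum r_{kl}x^kx'^{\,l}/kl$. So in $N$ variables
\[
F(x_1,\dots,x_N)\prod_{j<k}(x_j-x_k)=
\prod_{j<k}\theta(x_j-x_k)\,\prod_je^{ux_j}\Bigl(\frac{x_j}{\theta(x_j)}\Bigr)^N .
\]
Substitute $x_j=\der_{u_j}$, apply both sides to $f_1(u_1)\cdots f_N(u_N)$ for
the scaled basis of $\widehat U$, and set all $u_j=0$. By the bialternant formula
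for $s_\mu$, the left side gives $\sum c_\mu\Delta_\mu(\widehat U)$. The right
side gives the elliptic Wronskian of a basis of $U$.

The same computation with $r_{kl}=0$ gives $\Wr(\widehat U)$. The polynomial
$c_\mu$ has degree $|\mu|$, and its leading term does not depend on $r_{kl}$.
Therefore $\sum c_\mu\Delta_\mu$ is monic, and its coefficients have the same top
homogeneous components as the coefficients of $\Wr$. The latter form a
homogeneous system of parameters in a polynomial algebra, which is thus free over
them, of rank $d_\la$. A homogeneous basis remains a basis after lower order
terms are added to the parameters.
\end{proof}

For $W\in\Pc_n$, let $\Oc_\la(W)$ be the algebra of functions on the
scheme-theoretic fiber of $\Wr_\theta:\Omega_\la\to\Pc_n$ over $W$. It has
dimension $d_\la$.

\section{Bethe subalgebras $\Bc_n(z,p)$ of $\C[\Sg_n]$}\label{def}

Let $\Xc=\{(z,p)\in\C^n\times\C^n\mid z_a-z_b\notin\Gamma\text{ for }a\ne b\}$.
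For $(z,p)\in\Xc$ set
\begin{equation}\label{W}
W(u;z,p)=\sum_\pi\ \prod_{\{a,b\}\in\pi}\wp(z_a-z_b)\prod_{c\notin\pi}(u+p_c).
\end{equation}
The sum is over matchings, and $c\notin\pi$ means that $c$ is unmatched. The
coefficients of $W$ are the integrals of the elliptic Calogero--Moser system. We
call $(z,p)$ \emph{regular} if $W:\Xc\to\Pc_n$ is a submersion at $(z,p)$. We
call it \emph{real} if $T>0$ and
\[
z_a\in i\R+\tfrac\pi2\Z,\qquad p_a\in\R,\qquad a=1,\dots,n.
\]

Identify $\C[\Sg_n]$ with functions on $\Sg_n$ by
$\psi\mapsto\sum_w\psi(w)\,w$. Define operators
\[
(\rho(\si)\psi)(w)=\psi(w\si),\qquad(Z_j\psi)(w)=z_{w(j)}\psi(w),\qquad
(P_j\psi)(w)=p_{w(j)}\psi(w).
\]
The commutant of $\rho(\Sg_n)$ is $\C[\Sg_n]$ acting by left multiplication. The
classical elliptic Dunkl operators depend on dynamical variables $x_1,\dots,x_n$:
\begin{equation}\label{G}
G_j=P_j-\sum_{k\ne j}R_{jk},\qquad
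R_{jk}=\Phi(Z_j-Z_k,x_j-x_k)\,\rho(\si_{jk})=-R_{kj}.
\end{equation}

\begin{lem}[\cite{BFV}]
The operators $G_1,\dots,G_n$ commute.
\end{lem}

\begin{proof}
Fay's identity
\begin{equation}\label{Fay}
\Phi(a,x)\Phi(b,x')=\Phi(a-b,x)\Phi(b,x+x')+\Phi(b-a,x')\Phi(a,x+x')
\end{equation}
gives $R_{jk}R_{kl}+R_{kl}R_{lj}+R_{lj}R_{jk}=0$ for distinct $j,k,l$. Together
with $[P_j+P_k,R_{jk}]=0$ this yields the claim.
\end{proof}

By \eqref{Phi}, the shift $x_j\mapsto x_j+\pi$ does not change the operators
$G_k$, and the shift $x_j\mapsto x_j+iT$ replaces them by
$e^{-2iZ_j}G_ke^{2iZ_j}$.

Consider the algebra $\Dc=\C(x_1,\dots,x_n)[g_1,\dots,g_n]\rtimes\Sg_n$, where
$\Sg_n$ permutes both sets of commuting variables. The rational Dunkl elements
\[
y_j=g_j+\sum_{k\ne j}\frac1{x_j-x_k}\,\si_{jk}
\]
commute. Together with $x_1,\dots,x_n$ and $\Sg_n$ they generate the rational
Cherednik algebra $\Hc\subset\Dc$ at the critical level \cite{EG}. Put
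$f(x)=\sum_{l\ge1}\xi_lx^{l-1}$. Apply the automorphism $g_j\mapsto g_j+f(x_j)$
to identity \eqref{ratid} of the Appendix and expand in Schur functions:
\begin{equation}\label{D}
\prod_{j=1}^n\bigl(y_j+f(x_j)\bigr)=
\sum_\pi\prod_{\{j,k\}\in\pi}\frac1{(x_j-x_k)^2}
\prod_{l\notin\pi}\bigl(g_l+f(x_l)\bigr)=\sum_\mu D_\mu(x,g)\,s_\mu .
\end{equation}
The elements $D_\mu$ lie in $\Hc$ by the first expression, and are central by the
second. Let $\mg$ be the ideal $(x_1,\dots,x_n)$ of $\C[x]$.

\begin{lem}\label{order}
We have $D_\mu\in\mg^{|\mu|-n}\Hc$ for $|\mu|>n$, and for all $\mu$
\[
D_\mu\equiv\sum_{|B|=|\mu|}\ \sum_{\si\in\Sg_B}\chi^\mu(\si)\,\si
\prod_{b\notin B}y_b\pmod{\mg\Hc}.
\]
\end{lem}

\begin{proof}
For a set $c$ of indices, let $f[c]$ be the divided difference of $f$ at the
points $x_j$, $j\in c$. We claim that
\[
\prod_{j=1}^m\bigl(y_j+f(x_j)\bigr)=\sum_{B\subset\{1,\dots,m\}}\
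\sum_{\si\in\Sg_B}F_\si\,\si\prod_{b\le m,\ b\notin B}y_b,
\qquad F_\si=\prod_cf[c],
\]
where $c$ runs over the orbits of $\si$ in $B$. To pass from $m-1$ to $m$,
multiply by $y_m+f(x_m)$ on the left and use
\[
y_mF_\si=F_\si y_m+\sum_{j\in B}\frac{\si_{mj}(F_\si)-F_\si}{x_m-x_j}\,\si_{mj}
=F_\si y_m+\sum_{j\in B}F_{\si_{mj}\si}\,\si_{mj}.
\]
The permutations $\si_{mj}\si$ are obtained by inserting $m$ into a cycle of
$\si$ in all possible ways, and the term $f(x_m)$ adds $m$ as a fixed point. This
proves the claim.

The coefficient of $\xi_l$ in $f[c]$ is the complete homogeneous polynomial of
degree $l-|c|$. The lemma now follows from the Frobenius formula
$\prod_c\xi_{|c|}=\sum_\mu\chi^\mu(\si)s_\mu$.
\end{proof}

Let $\Mc=\C[[x_1,\dots,x_n]]\otimes\C[\Sg_n]$. Let $\si^x$ denote the permutation
of the variables $x_j$, and put $\hat\si=\si^x\otimes\rho(\si)$. Since
$\hat\si G_j\hat\si^{-1}=G_{\si(j)}$, the assignment $g_j\mapsto G_j$,
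$\si\mapsto\hat\si$ defines an action of $\Dc$ on $\C(x)\otimes_{\C[x]}\Mc$. The
element $y_j$ acts as
\begin{equation}\label{Y}
Y_j=P_j+\sum_{k\ne j}\Bigl(\frac1{x_j-x_k}-\Phi(Z_j-Z_k,x_j-x_k)
+\frac{1}{x_j-x_k}(\si^x_{jk}-1)\Bigr)\rho(\si_{jk}).
\end{equation}
By \eqref{Phi}, this operator preserves $\Mc$. So $\Mc$ is an $\Hc$-module.

\begin{prop}\label{bprop}
The matrix function $D_\mu(x,G)$ is holomorphic at $x=0$. Its value there is left
multiplication by an element $b_\mu=b_\mu(z,p)\in\C[\Sg_n]$, given by
\begin{equation}\label{bmu}
b_\mu\psi=\sum_{|B|=|\mu|}\ \sum_{\si\in\Sg_B}\chi^\mu(\si)\,\rho(\si)
\Bigl(\prod_{b\notin B}Y_b\;\psi\Bigr)\Big|_{x=0},\qquad\psi\in\C[\Sg_n].
\end{equation}
The elements $b_\mu$ commute. They are holomorphic on $\Xc$ and polynomial in
$p$, and $b_\mu(z,p)-\beta_\mu(p)$ has degree less than $n-|\mu|$ in $p$.
\end{prop}

\begin{proof}
The meromorphic matrix $D_\mu(x,G)$ preserves $\Mc$, so it is holomorphic at $0$.
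It commutes with all $\hat\si$, so its value at $0$ commutes with all
$\rho(\si)$. These values commute with each other since the $D_\mu$ do.
Lemma~\ref{order} gives \eqref{bmu}. The part of top degree in $p$ is obtained by
replacing $Y_b$ with $P_b$. Since $w\si=(w\si w^{-1})w$, it equals
$\beta_\mu(p)$.
\end{proof}

The \emph{Bethe subalgebra of elliptic type} $\Bc_n(z,p)$ is the unital
subalgebra of $\C[\Sg_n]$ generated by all $b_\mu$. For $\la\vdash n$, the
element $b_\la$ is a nonzero multiple of the central idempotent $e_\la$ of
$M_\la$. Hence $\Bc_n(z,p)$ contains the center. By Proposition~\ref{bprop}, its
rescaled generators tend to generators of the subalgebra of Gaudin type when the
momenta are large.

Let $*$ be the semilinear antiinvolution of $\C[\Sg_n]$ with $\si^*=\si^{-1}$.

\begin{prop}\label{herm}
If $(z,p)$ is real, then $b_\mu^*=b_\mu$ for all $\mu$.
\end{prop}

\begin{proof}
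For $z\in i\R+\frac\pi2\Z$ and real $x$ we have
$\overline{\Phi(z,x)}=\Phi(-z,x)$. So $G_1,\dots,G_n$ are commuting Hermitian
matrices for real $x_1,\dots,x_n$. Then $D_\mu(x,G)$ is Hermitian too. Let
$x\to0$.
\end{proof}

\section{Further properties of the Bethe subalgebras $\Bc_n(z,p)$}\label{more}

The next identity is an explicit case of a construction in \cite{EFMV},
\cite{C1}. The use of Liouville's theorem in its proof is taken from there.

\begin{prop}\label{dual}
We have $W(u;x,G)=W(u;z,p)\cdot\mathrm{id}$. Moreover,
\begin{equation}\label{bW}
\sum_\mu c_\mu(u)\,b_\mu=W(u;z,p).
\end{equation}
\end{prop}

\begin{proof}
The polynomial $W(u;x,g)$ is obtained by applying
$\exp\bigl(\sum_{j<k}\wp(x_j-x_k)\der_{g_j}\der_{g_k}\bigr)$ to
$\prod_l(u+g_l)$. The middle expression in \eqref{D} is obtained in the same way
from $x^{-2}$ in place of $\wp$ and $\prod_l(g_l+f(x_l))$. On this expression
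$\der_{\xi_l}$ acts as $\sum_jx_j^{l-1}\der_{g_j}$, and $\der_{g_j}^2$ acts as
zero. Hence \eqref{cmu} gives
\begin{equation}\label{WD}
W(u;x,G)=\sum_\mu c_\mu(u)\,D_\mu(x,G).
\end{equation}
The series converges $\mg$-adically by Lemma~\ref{order}. Thus $W(u;x,G)$ is
holomorphic at $x=0$. It therefore has no pole along any hyperplane $x_j=x_k$,
and by quasi-periodicity it is entire.

Its matrix entry with indices $w,w'$ is $\pi$-periodic in $x_j$ and is multiplied
by $\exp(2iz_{w'(j)}-2iz_{w(j)})$ under $x_j\mapsto x_j+iT$. The $z_a$ are
distinct modulo $\Gamma$. Expanding in Fourier series, we see that the entry is
zero for $w\ne w'$ and is independent of $x$ for $w=w'$.

To find the diagonal entry, take $x_j=-z_{w(j)}$ for all $j$. Since
$\Phi(z,-z)=0$, we get $(G_j\psi)(w)=p_{w(j)}\psi(w)$ for all $\psi$. So the
entry equals $W(u;z,p)$. Formula \eqref{bW} is \eqref{WD} at $x=0$.
\end{proof}

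\begin{cor}\label{specG}
Let $x_1,\dots,x_n$ be distinct modulo $\Gamma$. The equation
$W(u;x,g)=W(u;z,p)$ has $n!$ solutions $g\in\C^n$, counted with multiplicities.
They are the joint eigenvalues of $G_1,\dots,G_n$, with the same multiplicities.
\end{cor}

\begin{proof}
The leading terms of the coefficients of $W(u;x,g)$ are the elementary symmetric
polynomials in $g$. So the equation defines a $\C[p]$-algebra that is free of
rank $n!$. For large generic $p$, the operators $G_j$ have $n!$ distinct joint
eigenvalues, as the $P_j$ do. By Proposition~\ref{dual}, these are all the
solutions. Hence, for such $p$, any polynomial in $g$ has the same characteristic
polynomial on this algebra and on $\C[\Sg_n]$. This equality is polynomial in
$p$, so it holds for all $p$.
\end{proof}

\begin{thm}\label{spec}
Let $(z,p)\in\Xc$ and $W=W(u;z,p)$. Let $\la\vdash n$ have at most $N$ parts.
\begin{enumerate}
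\item[i)] There is an epimorphism $\Oc_\la(W)\to e_\la\Bc_n(z,p)$ that sends the
function $U\mapsto\Delta_\mu(\widehat U)$ to $e_\la b_\mu$, for every $\mu$.
\item[ii)] Every $U\in\Omega_\la$ with $\Wr_\theta(U)=W$ gives a joint eigenvalue
of $\Bc_n(z,p)$ on $M_\la$. The dimension of the generalized eigenspace equals
the multiplicity of $U$.
\item[iii)] If $(z,p)$ is regular, then the map in {\rm i)} is an isomorphism and
$M_\la$ is the regular representation of $\Oc_\la(W)$. In this case $\Bc_n(z,p)$
is a maximal commutative subalgebra of $\C[\Sg_n]$, of dimension
$\sum_{\la\vdash n}d_\la$.
\end{enumerate}
\end{thm}

\begin{proof}
i) Let $D,D'$ be central in $\Hc$, with $D\equiv\sum_\si\si\,m_\si(y)$ and
$D'\equiv\sum_{\si'}\si'm'_{\si'}(y)$ modulo the right ideal $\mg\Hc$. This ideal
is stable under left multiplication by $\Sg_n$, so
\[
DD'\equiv\sum_\si\si D'm_\si(y)\equiv\sum_{\si,\si'}\si\si'\,m'_{\si'}(y)\,m_\si(y).
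\]
Thus central elements multiply modulo $\mg\Hc$ as in the tensor product of the
algebras $\C[\Sg_n]$ and $\C[y]$.

Let $F$ be a polynomial such that $F(\Delta_\mu)=0$ on $\Omega_\la$. By
Theorem~\ref{KP}, we have $e_\la F(\beta_\mu(y))=0$ for generic $y\in\C^n$, and
hence identically. By Lemma~\ref{order}, we get $e_\la F(D_\mu)\in\mg\Hc$. This
element maps $\Mc$ to $\mg\Mc$. Since $\rho(e_\la)$ is multiplication by $e_\la$,
it follows that $e_\la F(b_\mu)=0$. So the assignment in i) defines a
homomorphism from $\C[\Omega_\la]$. It factors through $\Oc_\la(W)$ by
Lemma~\ref{WrPl} and \eqref{bW}.

ii) Let $p=Kp^0$ with $p^0$ generic. Then $K^{|\mu|-n}b_\mu\to\beta_\mu(p^0)$ as
$K\to\infty$. So on a nonempty open subset of $\Xc$ the $b_\mu$ have $d_\la$
distinct joint eigenvalues on $M_\la$. By i) and Lemma~\ref{WrPl}, they exhaust
the fiber. On this subset, each element of $\C[\Omega_\la]$ has the same
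characteristic polynomial on $M_\la$ and on $\Oc_\la(W)$. Both polynomials are
holomorphic on the connected manifold $\Xc$, so they agree everywhere.

iii) Let $\Oc$ be the ring of germs of holomorphic functions on $\Xc$ at $(z,p)$.
By i), the finite $\Oc$-algebra $\Oc\otimes_{\C[\Pc_n]}\C[\Omega_\la]$ acts on
$\Oc\otimes M_\la$. This algebra is the product of the local rings $\Oc_U$ of the
analytic space $\Xc\times_{\Pc_n}\Omega_\la$ at the points $(z,p,U)$. Since $W$
is a submersion at $(z,p)$, each $\Oc_U$ is a regular ring of dimension $2n$.

The corresponding summand of $\Oc\otimes M_\la$ is free over $\Oc$, so it has
depth $2n$. By the Auslander--Buchsbaum formula it is free over $\Oc_U$, and by
ii) its rank is one. Reducing modulo the maximal ideal of $\Oc$, we see that
$M_\la$ is free of rank one over $\Oc_\la(W)$. Finally, a commutative algebra
acts faithfully in its regular representation and coincides with its commutant
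there.
\end{proof}

The following statement is an elliptic counterpart of
\cite[Theorem~7.5]{MTV1}.

\begin{cor}\label{real}
Let $(z,p)$ be real, and let $U\subset\C[u]$ satisfy $\Wr_\theta(U)=W(u;z,p)$.
Then $U$ has a basis of real polynomials. If $(z,p)$ is also regular, then $U$ is
a point of multiplicity one in the fiber.
\end{cor}

\begin{proof}
By Theorem~\ref{spec}\,ii) and Proposition~\ref{herm}, the numbers
$\Delta_\mu(\widehat U)$ are eigenvalues of Hermitian operators. So $\widehat U$
is real, and hence so is $U$. The algebra $\Bc_n(z,p)$ is semisimple. In the
regular case $\Oc_\la(W)$ is therefore reduced, by Theorem~\ref{spec}\,iii).
\end{proof}

\section{Level set of the equilibrium}\label{sol}

From now on $T=n\kappa$ with $\kappa>0$. Set $z^\circ_a=i\kappa a$. Then
$\wp(z_a^\circ-z_b^\circ)=-J(a-b)$, and so
\[
W(u;z^\circ,0)=W_{n,\kappa}(u).
\]
We describe the level set $W=W_{n,\kappa}$ by means of Darboux transformations of
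the Lam\'e potential.

Let $\vartheta$ be the function \eqref{theta} with $T$ replaced by $\kappa$. Its
lattice of zeros is $\widetilde\Gamma=\pi\Z+i\kappa\Z$. Put
$\zeta=\vartheta'/\vartheta$, $\tilde\wp=-\zeta'$, and
\[
h(s)=\zeta(s+i\kappa/2)+i=2\sum_{m\ge1}\frac{\sin2ms}{\sinh m\kappa},
\qquad s\in\R.
\]
The function $h$ is real and $\pi$-periodic, and $\tilde\wp$ has only two zeros
modulo $\widetilde\Gamma$. So $h$ has exactly two critical points per period, and
$\tilde\wp$ has no real zeros. In particular, $\zeta$ is strictly decreasing on
$(0,\pi)$.

Fix a maximum point of $h$. For $r=1,\dots,n-1$ there is a unique interval
$[s_{r,-},s_{r,+}]$ of length $\pi r/n$ that contains this point and satisfies
$h(s_{r,-})=h(s_{r,+})$. These intervals are strictly nested. Define positive
numbers $\omega_r$ and $\gamma_{rq}$, $r<q$, by
\[
\omega_r=\frac{h'(s_{r,-})-h'(s_{r,+})}4,\qquad
\gamma_{rq}^4=\frac{\vartheta(s_{r,+}-s_{q,+})\,\vartheta(s_{r,-}-s_{q,-})}
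{\vartheta(s_{r,+}-s_{q,-})\,\vartheta(s_{r,-}-s_{q,+})}.
\]
For $x_0\in\C$ and points $(a_{r,+}:a_{r,-})\in\PP^1$, define the \emph{soliton}
\begin{equation}\label{tau}
\tau(x,t)=\sum_{\eps\in\{\pm1\}^{n-1}}
\vartheta\Bigl(x+x_0+\frac\pi{2n}\sum_rr\eps_r\Bigr)
\prod_ra_{r,\eps_r}e^{\eps_r\omega_rt}\prod_{r<q}\gamma_{rq}^{\eps_r\eps_q}.
\end{equation}
The two substitutions
\[
x_0\mapsto x_0+\pi,\qquad
(x_0,a_{r,\pm})\mapsto(x_0+i\kappa,\ e^{\pm i\pi r/n}a_{r,\pm})
\]
multiply $\tau$ by nonvanishing functions of $x$. Let $\Sc$ be the quotient of
$\C\times(\PP^1)^{n-1}$ by these substitutions. It is a compact connected complex
manifold.

All terms of \eqref{tau} have the same automorphy factors with respect to
$\Gamma$. They belong to an $n$-dimensional space of theta functions with $n$
zeros modulo $\Gamma$. We show below that $\tau(\cdot,t)$ never vanishes
identically. Thus
\begin{equation}\label{C}
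\tau(x,t)=C(t)\,e^{imx}\prod_{j=1}^n\theta\bigl(x-x_j(t)\bigr),\qquad m\in\Z,
\end{equation}
where $C$ and $m$ depend on the choice of representatives $x_j$ of the zeros.

For $(x,g)\in\Xc$, Krichever's Lax matrix $L(\alpha)=L(\alpha;x,g)$ has entries
\[
L_{jj}=g_j+\eta(\alpha),\qquad L_{jk}=\Phi(x_j-x_k,\alpha),\quad j\ne k.
\]

\begin{prop}\label{poles}
For every $t\in\C$, the function $\tau(\cdot,t)$ is not identically zero. If its
zeros are simple, then
\begin{gather}
\det\bigl(u+L(\alpha;x,\dot x)\bigr)=
\prod_{k=0}^{n-1}\Bigl(u+\zeta\Bigl(\frac{\alpha+\pi k}n\Bigr)\Bigr),\label{curve}\\
W(u;x,\dot x)=W_{n,\kappa}(u),\qquad
\ddot x_j=\sum_{k\ne j}\wp'(x_j-x_k).\label{motion}
\end{gather}
\end{prop}

\begin{proof}
For a suitable constant $c$ independent of $v$, the Lam\'e functions
\[
\phi_v(x,t)=\frac{\vartheta(x+v)}{\vartheta(x)\,\vartheta(v)}\,
\exp\bigl(-x\zeta(v)+t\,\tilde\wp(v)/2+ct\bigr)
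\]
solve the equation
\begin{equation}\label{heat}
\der_t\psi=\tfrac12\der_x^2\psi-V\psi
\end{equation}
with $V=\tilde\wp(x)$. The function $e^{x\zeta(v)}\phi_v$ is $\pi$-periodic in
$x$ and is multiplied by $e^{-2inv}$ under $x\mapsto x+iT$. Hence the two
functions $\phi_v$ with $v=s_{r,\pm}+i\kappa/2$ have the same multipliers with
respect to $\Gamma$. Let $\varphi_r$ be a nonzero linear combination of them.

Expand $\vartheta(x)\Wr[\varphi_1,\dots,\varphi_{n-1}]$ by formula \eqref{FS} of
the Appendix. The quantity
$\vartheta(s_{r,\eps}-s_{q,\eps'})\gamma_{rq}^{-\eps\eps'}$ is a product of a
function of $\eps$ and a function of $\eps'$. So, after rescaling the
coefficients of the $\varphi_r$ and shifting $x$, we obtain \eqref{tau} times the
exponential of a linear function of $x,t$. Every soliton arises in this way. By
\eqref{FS}, the functions $\phi_v$ with distinct $v$ modulo $\widetilde\Gamma$
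are linearly independent. So are the $\varphi_r$, and hence
$\tau(\cdot,t)\not\equiv0$.

Let $v$ be real with $\alpha=nv\notin\pi\Z$. By the Darboux--Crum formula
\cite{MS}, the function
\[
\psi=\Wr[\varphi_1,\dots,\varphi_{n-1},\phi_v]\big/\Wr[\varphi_1,\dots,\varphi_{n-1}],
\]
with $x$ shifted as above, solves \eqref{heat} with
$V=-\der_x^2\log\tau=\sum_j\wp(x-x_j)$. It is nonzero and has the multipliers of
$\phi_v$, and $\tau\psi$ is entire by \eqref{FS}. Hence
\[
\psi=e^{-x\zeta(v)}\sum_k\psi_k\,\Phi(x-x_k,\alpha)
\]
for a nonzero vector $(\psi_k)$.

Put $X=x-x_j(t)$ and expand $\psi=\sum_{l\ge-1}q_lX^l$ and
$V=X^{-2}+V_0+V_1X+\cdots$. The coefficients of $X^{-2},X^{-1},X^0$ in
\eqref{heat} give
\begin{equation}\label{Laurent}
q_0=-q_{-1}\dot x_j,\qquad\dot q_{-1}=-q_1-V_0q_{-1},\qquad
\dot q_0-q_1\dot x_j=-V_0q_0-V_1q_{-1}.
\end{equation}
The first equality, taken for all $j$, says that $(\psi_k)$ is an eigenvector of
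$L(\alpha;x,\dot x)$ with eigenvalue $\zeta(v)$. For $0<\alpha<\pi$, the $n$
numbers $\zeta((\alpha+\pi k)/n)$ are distinct. This proves \eqref{curve}.

The eigenvectors form a basis, so for each $j$ we can choose $v$ with
$q_{-1}\ne0$. Then \eqref{Laurent} gives $\ddot x_j=V_1$, which is the second
equality in \eqref{motion}. By \eqref{curve} and \eqref{DP}, the polynomial
$W(u;x,\dot x)$ is the same for all solitons. If all $a_{r,-}$ vanish, the zeros
of $\tau$ are at rest and form a translate of $\widetilde\Gamma$. So this
polynomial is $W_{n,\kappa}$.
\end{proof}

Call a soliton \emph{full} if all $a_{r,\pm}$ are nonzero.

\begin{lem}\label{rigid}
Let $\tau,\tau'$ be full solitons, and fix a sign. Suppose that $\tau'(x,t)$ and
$\tau(x,\pm t)$ have the same divisor of zeros in $x$ for all small $t$. Then
$\tau'(x,t)=c\,e^{imx}\tau(x,\pm t)$ with constants $c,m$. If the sign is $+$,
then $\tau$ and $\tau'$ define the same point of $\Sc$.
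\end{lem}

\begin{proof}
By \eqref{C}, the ratio has the form $c(t)e^{imx}$. The function $c(t)$ is a
ratio of exponential polynomials. By Proposition~\ref{poles} it has no zeros or
poles, so $c(t)=c\,e^{c_1t}$. As $t\to+\infty$, both solitons are asymptotic to
nonzero functions of $x$ times $\exp(t\sum\omega_r)$. Hence $c_1=0$.

Let the sign be $+$. The leading terms show that $x_0'\equiv x_0$ modulo
$\widetilde\Gamma$. We may assume that $x_0'=x_0$ and $a_{r,+}=a'_{r,+}=1$, and
then $\tau'=\tau$. The functions $\vartheta(x+\pi k/n)$, $0\le k<n$, are linearly
independent, as their Fourier series show. So we can compare separately the terms
of \eqref{tau} with a given value of $\sum_{\eps_q=-1}\omega_q$ and a given
residue of $\sum_{\eps_q=-1}q$ modulo $n$. For the value $\omega_r$ and the
residue $r$, the coefficient is a nonzero multiple of $a_{r,-}$ plus a polynomial
in those $a_{q,-}$ with $\omega_q<\omega_r$. By induction on $\omega_r$, we get
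$a'_{r,-}=a_{r,-}$.
\end{proof}

Let $\nu:\Sc\to\Sym^n(\C/\Gamma)$ send a soliton to its divisor of zeros at
$t=0$.

\begin{prop}\label{degree}
The map $\nu$ is finite of degree $n!$. For $x$ outside a proper analytic subset,
the velocities $g=\dot x(0)$ of the $n!$ solitons in $\nu^{-1}(x)$ are distinct.
They are all the solutions of $W(u;x,g)=W_{n,\kappa}(u)$, and each point $(x,g)$
is regular.
\end{prop}

\begin{proof}
The sum of the zeros equals $-nx_0+\mathrm{const}$ modulo $\Gamma$. It determines
$n$ values of $x_0$ modulo $\widetilde\Gamma$. For fixed $x_0$, formula
\eqref{tau} gives a multilinear map $(\PP^1)^{n-1}\to\PP^{n-1}$. It has no base
points by Proposition~\ref{poles}, so it is finite of degree $(n-1)!$.

For generic $x$, the fiber of $\nu$ consists of $n!$ full solitons with simple
zeros. By the differential equation in \eqref{motion} and Lemma~\ref{rigid},
their velocities are distinct. By Corollary~\ref{specG}, these are all the
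solutions and each of them is simple. Hence $\der W/\der g$ is invertible there.
\end{proof}

\begin{prop}\label{regreal}
There is a real regular point $(z,p)\in\Xc$ with $W(u;z,p)=W_{n,\kappa}(u)$.
\end{prop}

\begin{proof}
The solitons with $x_0\in i\R$ and $a_{r,-}=\overline{a_{r,+}}$ form a totally
real submanifold of $\Sc$ of real dimension $n$. It lies in no proper analytic
subset. So one of these solitons has simple zeros at $t=0$ and gives a regular
point $(x,g)=(x(0),\dot x(0))$. We show that this point is real.

Replacing $\eps$ by $-\eps$ in \eqref{tau} gives
$\overline{\tau(-\bar x,-\bar t)}=-\tau(x,t)$. Choose the zeros with
$0\le\operatorname{Im}x_j<T$. Then there is an involution $j\mapsto j'$ such that
\[
x_{j'}\equiv-\bar x_j\pmod\pi,\qquad g_{j'}=\bar g_j .
\]
It suffices to prove that $j'=j$ for all $j$. For real $\alpha$ we have
$\overline{L_{jk}}=L_{k'j'}$. So $L(\alpha)$ is self-adjoint for the
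nondegenerate Hermitian form $\langle\psi,\psi\rangle=\sum_j\psi_j\bar\psi_{j'}$.

Let $v\in(0,\pi)$ and $nv\notin\pi\Z$. By \eqref{curve}, the matrix $L(nv)$ has
simple real spectrum. Hence the form is nonzero on its eigenline $\ell(v)$ with
eigenvalue $\zeta(v)$.

We check that $\ell(v)$ extends continuously to $v=\pi k/n$, $0<k<n$, and stays
nonisotropic. The matrix $L(\alpha)$ is $\pi$-periodic. The matrix
$\alpha L(\alpha)$ is holomorphic at $\alpha=0$, where all its entries equal $1$.
Its spectral projector for the eigenvalue near $n$ is holomorphic, and is
self-adjoint for real $\alpha$. So the form is nondegenerate on the kernel of this
projector. On the kernel, $\alpha L(\alpha)$ vanishes at $\alpha=0$, so
$L(\alpha)$ is holomorphic there. Its eigenvalues $\zeta((\alpha+\pi k)/n)$,
$0<k<n$, are real and distinct for small real $\alpha$, including $\alpha=0$.
This gives the extension.

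Consequently, the sign of the form on $\ell(v)$ is the same for all
$v\in(0,\pi)$. The eigenlines of $L(\alpha)$ are orthogonal and span $\C^n$, so
the form is definite. If $j'\ne j$, the $j$-th coordinate vector would be
isotropic. Hence $j'=j$.
\end{proof}

\section{Homogeneous Bethe subalgebra $\Ac_{n,\kappa}$ of $\C[\Sg_n]$}\label{homo}

Set $\Ac_{n,\kappa}=\Bc_n(z^\circ,0)$. In this section the operators \eqref{G}
are taken at $(z,p)=(z^\circ,0)$. Let $\Phi'=\der_z\Phi$ and
\[
A(x)=\sum_{j<k}R'_{jk},\qquad
R'_{jk}=\Phi'(Z_j-Z_k,x_j-x_k)\,\rho(\si_{jk})=R'_{kj}.
\]
By \eqref{Phi}, the matrix $A(x)$ is holomorphic wherever
$x_j-x_k\notin\Gamma\setminus\{0\}$ for all $j,k$. Since $\Phi'(z,0)=-\wp(z)$,
the operator $A(0)$ is left multiplication by $H$. The next lemma is the Lax
equation at the equilibrium, cf.~\cite{C1}, \cite{C2}.

\begin{lem}\label{AG}
We have $[A,G_j]=0$ for all $j$. Hence $H$ commutes with $\Ac_{n,\kappa}$.
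\end{lem}

\begin{proof}
The terms of $[A,\sum_kR_{jk}]$ that involve three given indices $j,k,l$ add up
to $K_{jkl}+K_{jlk}$, where
\[
K_{jkl}=R'_{jl}R_{jk}-R_{jk}R'_{kl}+R'_{kl}R_{jl}-R_{jl}R'_{jk}.
\]
Take the derivative of \eqref{Fay} with respect to $b$, at $a=Z_j-Z_k$,
$b=Z_j-Z_l$, $x=x_j-x_k$, $x'=x_k-x_l$. It says that $K_{jkl}=0$. The derivative
of $\Phi(z,x)\Phi(-z,x)=\wp(x)-\wp(z)$ with respect to $z$ gives
$[R'_{jk},R_{jk}]=-\wp'(Z_j-Z_k)$. Therefore
$[A,G_j]=\sum_{k\ne j}\wp'(Z_j-Z_k)$. This is zero, because $\wp'$ is odd and has
period $in\kappa$. So $A(x)$ commutes with $D_\mu(x,G)$, and we let $x\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Corollary~\ref{real}, applied at the point given by Proposition~\ref{regreal},
proves iv). Now apply Theorem~\ref{spec}\,i),\,ii) at the point $(z^\circ,0)$.
They show that $\Ac_{n,\kappa}$ has $d_\la$ distinct joint eigenvalues on
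$M_\la$, one for each solution $U\in\Omega_\la$ of \eqref{BAE}. Since
$\Ac_{n,\kappa}$ contains the center, this proves ii).

It also shows that $\Ac_{n,\kappa}$ is the algebra of all diagonal matrices in
$\bigoplus_\la\End(M_\la)=\C[\Sg_n]$ for suitable bases. So it is maximal
commutative, and it contains $H$ by Lemma~\ref{AG}. Item iii) follows by the
Schur--Weyl duality.
\end{proof}

\begin{example}
Let $N=2$ and $\la=(n-1,1)$, and let $U$ be spanned by $f_1$ and $u-c$. Equation
\eqref{BAE} reads $(u-c)\,\theta(\der_u)f_1-\theta'(\der_u)f_1=W_{n,\kappa}$.
Applying $\theta(\der_u)$ gives
$(u-c)\,\theta(\der_u)^2f_1=\theta(\der_u)W_{n,\kappa}$. By \eqref{curve} and
\eqref{DP} with $\alpha\to0$, the right side equals
$n\prod_{k=1}^{n-1}(u+\zeta(\pi k/n))$. So $c=-\zeta(\pi k/n)$. As
$\kappa\to\infty$, these numbers tend to the one-magnon Bethe roots
$-\cot(\pi k/n)$ of the Heisenberg chain.
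\end{example}

Let $\Sc_0\subset\Sc$ be the finite set of solitons such that
\begin{equation}\label{collide}
\tau(x,0)=\mathrm{const}\cdot e^{imx}\,\theta(x)^n
\end{equation}
for some $m$. For each of the $n$ possible values of $x_0$, this is a system of
$n-1$ multilinear equations on $(\PP^1)^{n-1}$. For $\tau\in\Sc_0$, let $d(\tau)$
be the local degree of $\nu$ at $\tau$, and set
\begin{equation}\label{E}
E(\tau)=\frac1\pi\int_0^\pi\frac{\der_t\tau}{\tau}\Bigl(x+\frac{iT}2,\,0\Bigr)\,dx .
\end{equation}

\begin{thm}\label{energy}
The characteristic polynomial of $H$ on $\C[\Sg_n]$ is
\[
\det(u-H)=\prod_{\tau\in\Sc_0}\bigl(u-E(\tau)\bigr)^{d(\tau)}.
\]
More precisely, let $N=n$. Each $\tau\in\Sc_0$ determines a solution $U$ of
\eqref{BAE} by $\Delta_\mu(\widehat U)=\lim D_\mu(x,\dot x)$. The limit is over
generic solitons tending to $\tau$, with the zeros $x_j$ chosen near $0$. Every
solution arises in this way, and $H$ acts on the eigenline of $U$ as $E(\tau)$.
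\end{thm}

\begin{proof}
Take a generic soliton and representatives $x_1,\dots,x_n$ of its zeros at $t=0$.
By Corollary~\ref{specG} and Proposition~\ref{degree}, the vector $\dot x$ is a
simple joint eigenvalue of $G_1,\dots,G_n$. By Lemma~\ref{AG}, the matrix $A(x)$
acts on the eigenline by a scalar $e$. We claim that
\begin{equation}\label{eC}
e=\dot C(0)/C(0),
\end{equation}
where $C$ is defined by \eqref{C}.

The difference $\delta=e-\dot C/C$ does not depend on the order of the zeros, and
does not change under $x_j\mapsto x_j+\pi$. Under $x_j\mapsto x_j+iT$, the
operators $G_k$ are conjugated by $e^{-2iZ_j}$, and $A$ becomes
$e^{-2iZ_j}(A+2iG_j)e^{2iZ_j}$. So $e$ increases by $2i\dot x_j$. The function $C$
is multiplied by $-e^{2ix_j(t)-T}$, so $\dot C/C$ increases by the same amount.
Hence $\delta$ is a single-valued holomorphic function on the complement of a
proper analytic subset of $\Sc$.

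Near any given point of $\Sc$, choose the representatives so that zeros that
coincide modulo $\Gamma$ at this point coincide in $\C$. Then $A(x)$ is bounded,
and $C$ is holomorphic and nonvanishing as a function of $t$ and of the
parameters. Thus $\delta$ is locally bounded. It extends to the compact connected
manifold $\Sc$, and so it is constant.

Conjugation by $\psi(w)\mapsto\sign(w)\psi(w)$ changes the signs of $A$ and of
all $G_j$. So the soliton $\tau'$ with data $(x,-\dot x)$ has the eigenvalue
$-e$. By \eqref{motion} and Lemma~\ref{rigid}, we have
$\tau'(x,t)=c\,e^{imx}\tau(x,-t)$, so $\dot C/C$ also changes sign. Hence
$\delta=-\delta$, which proves \eqref{eC}.

Now let $x$ be generic and small. Exactly $d(\tau)$ of the solitons in
$\nu^{-1}(x)$ are close to $\tau\in\Sc_0$. For each of them, the logarithmic
derivative in $t$ at a point $x'$ equals
$\dot C/C-\sum_j\dot x_j\,\eta(x'-x_j)$. The mean of $\eta(x'-x_j)$ over
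$x'\in[0,\pi]+iT/2$ does not depend on $j$, and $\sum_j\dot x_j=0$ by
\eqref{motion}. So $\dot C/C$ equals the integral \eqref{E} for this soliton,
which tends to $E(\tau)$.

The numbers $D_\mu(x,\dot x)$ are eigenvalues of the bounded matrices
$D_\mu(x,G)$. They therefore extend to holomorphic functions on $\Sc$ near
$\tau$. As $x\to0$, the commuting matrices $A(x)$ and $D_\mu(x,G)$ tend to $H$
and $b_\mu$, and their joint spectra converge, with multiplicities. Together with
Theorem~\ref{spec}, this proves all the assertions.
\end{proof}

\begin{rem}
By Theorem~\ref{main}, the projector onto the eigenline of $U$ is the Lagrange
interpolation polynomial in the elements \eqref{bmu} at the points
$(\Delta_\mu(\widehat U))_\mu$. We have not compared the resulting eigenvectors
with the coordinate wave functions of \cite{I2}, \cite{KL}.
\end{rem}

\appendix
\section{Determinant identities}

\subsection{Characteristic polynomial of the Lax matrix}
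For $(x,g)\in\Xc$,
\begin{equation}\label{DP}
\det\bigl(u+L(\alpha;x,g)\bigr)=\frac{\theta(\alpha+\der_u)}{\theta(\alpha)}\,W(u;x,g),
\end{equation}
cf.~D'Hoker and Phong \cite{DP}. The operator on the right is invertible on
polynomials. To prove \eqref{DP}, write the Frobenius determinant formula as
\[
\det\bigl(\theta(\epsilon_j)\,\Phi(x_{jk}+\epsilon_j,\alpha)\bigr)=
\frac{\theta(\alpha+\sum_j\epsilon_j)}{\theta(\alpha)}
\prod_{j<k}\frac{\theta(x_{jk}+\epsilon_j-\epsilon_k)\,\theta(x_{jk})}
{\theta(x_{jk}+\epsilon_j)\,\theta(x_{jk}-\epsilon_k)},
\]
where $x_{jk}=x_j-x_k$. Multiply the $j$-th row by $e^{\epsilon_j(u+g_j)}$ and
work modulo all $\epsilon_j^2$. The matrix becomes
$1+\operatorname{diag}(\epsilon)(u+L)$, and the factor indexed by $j<k$ becomes
$1+\epsilon_j\epsilon_k\wp(x_{jk})$. Now compare the coefficients of
$\epsilon_1\cdots\epsilon_n$.

\subsection{Product of the rational Dunkl elements}
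The following identity in $\Dc$ is well known:
\begin{equation}\label{ratid}
y_1\cdots y_n=\sum_\pi\prod_{\{j,k\}\in\pi}\frac1{(x_j-x_k)^2}\prod_{l\notin\pi}g_l .
\end{equation}
We recall the argument. Symmetric polynomials in the $y_j$ are central in $\Hc$
\cite[Section~4]{EG}. So they lie in $\mathbb K^{\Sg_n}$, where
$\mathbb K=\C(x,g)$. Let $\Dc$ act on $\mathbb K$. For $F\in\mathbb K$ fixed by
the stabilizer of $1$, consider the vector $(F,\si_{12}F,\dots,\si_{1n}F)$. Such
vectors span $\mathbb K^n$.

Replacing $F$ by $y_1F$ multiplies this vector by the matrix $L^0$ with
$L^0_{jj}=g_j$ and $L^0_{jk}=(x_j-x_k)^{-1}$. So $L^0$ is annihilated by the
polynomial $\prod_j(u-y_j)$. Since $L^0$ has distinct eigenvalues, this is its
characteristic polynomial, and $y_1\cdots y_n=\det L^0$. Finally, the computation
proving \eqref{DP}, with the Cauchy determinant in place of the Frobenius
determinant, shows that $\det L^0$ equals the right side of \eqref{ratid}.

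\subsection{Wronskians of Lam\'e functions}
There is a constant $K_m\ne0$ such that at $t=0$
\begin{equation}\label{FS}
\vartheta(x)\Wr[\phi_{v_1},\dots,\phi_{v_m}]=K_m\,
\vartheta\Bigl(x+\sum_jv_j\Bigr)\,
\frac{\prod_{j<k}\vartheta(v_j-v_k)}{\prod_j\vartheta(v_j)^m}\,
e^{-x\sum_j\zeta(v_j)} .
\end{equation}
Indeed, $\phi_v=x^{-1}+O(x)$ for every $v$, so the Wronskian has at most simple
poles on $\widetilde\Gamma$. Both sides are thus entire in $x$. They have the same
automorphy factors, those of a theta function of order one, so it suffices to
compare them at $x=0$.

For $l\ge2$, the coefficient of $x^{l-1}$ in $\phi_v$ is an elliptic function of
$v$ whose only pole is at $v=0$, of order exactly $l$. Hence the left side at
$x=0$ is a nonzero constant times the determinant with rows
$\bigl(1,\tilde\wp(v_j),\tilde\wp'(v_j),\dots,\tilde\wp^{(m-2)}(v_j)\bigr)$. The
Frobenius--Stickelberger formula for this determinant gives \eqref{FS}.

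\end{document}
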